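# Continuous circle actions on projective hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Every smooth hypersurface in $\mathbb{CP}^4$ admits an effective continuous circle action which is smooth away from finitely many points. This includes the quintic threefold, which admits no non-trivial smooth circle action. In degree at least three, no torus of larger dimension can act effectively. The construction extends to cyclic covers of projective space and, under a congruence condition on the degree, to all odd dimensions $n\ge3$.*

## 0. Introduction

Let $X\subset\mathbb{CP}^{n+1}$ be a smooth hypersurface of degree $d\ge 3$ and complex dimension $n\ge3$. It is simply connected and has finitely many holomorphic automorphisms. It is Calabi–Yau when $d=n+2$, and has negative first Chern class when $d>n+2$. Yau asked whether a Calabi–Yau manifold with finite fundamental group, or an algebraic manifold with negative first Chern class, can carry a non-trivial topological action of a compact continuous group (Problem 2013013, as quoted in [HLLS]).

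Han, Li, Liu and Shen [HLLS] recently gave examples of both kinds: simply connected threefolds with smooth semifree circle actions. C. Shen [S] constructed a Calabi–Yau threefold with a smooth action of $SO(3)$. These threefolds all have $b_2=2$.

For $b_2=1$ the known results in dimension three are negative. Dessai and Wiemeler [DW] proved that a three-dimensional complete intersection with a non-trivial smooth circle action is diffeomorphic to $\mathbb{CP}^3$ or to the quadric. Their argument also excludes smooth circle actions on every simply connected Calabi–Yau threefold with $b_2=1$ and torsion-free homology [HLLS, Proposition 2.5]. They observed that non-spin complete intersection *surfaces* do carry continuous actions, by Freedman's classification. None of this decides Yau's question, which concerns topological actions, for the quintic threefold.

We decide it here for all three-dimensional hypersurfaces. **Each of them admits an effective continuous circle action.** For $d\ge3$ the action can be chosen smooth outside $d$ points, and no two-dimensional torus acts effectively (Theorem 3.3). In particular there are Calabi–Yau threefolds and canonically polarized threefolds which admit continuous circle actions but no smooth ones.

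We also obtain circle actions on all hypersurfaces of dimension seven and, in every odd dimension $n\geq 3$, on those of degree $d\equiv0,\pm1,2 \pmod 8$ (Theorem 3.2). We do not treat even dimensions. A Kervaire invariant also leaves some degrees undecided in the odd dimensions other than $3$ and $7$.

The proof degenerates $X$ to a singular hypersurface $X_0$ which has an algebraic $\mathbb C^*$-action and is nevertheless a topological manifold. Hypersurfaces with these two properties were found by Barthel and Dimca [BD], among those of the form
$$x_0^ax_1^{d-a}+x_1x_2^{d-1}+\dots+x_{n-1}x_n^{d-1}+x_{n+1}^d=0 .$$
We use the exponent $a=d-1$, for which the action fixes a whole line. Topologically, $X$ is recovered from $X_0$ by adding copies of $S^n\times S^n$, and along the fixed line these can be added equivariantly. The splitting of such summands from hypersurfaces, and the role of the Kervaire invariant in it, go back to Wood, Morita and Libgober; see [Wo]. The use of the genus of a fixed surface to account for $b_3$ also appears in [HLLS].

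Section 1 collects facts about isolated singularities and computes the monodromy of chain polynomials. Section 2 studies $X_0$. In Section 3 we construct the actions, and bound the dimension of an acting torus by fixed point localization. Section 4 returns to Yau's question. The appendix lists the facts about continuous actions that we use.

## 1. Preliminaries

Throughout, $n\geq3$ is odd. We write $W_g$ for the connected sum of $g$ copies of $S^n\times S^n$.

### 1.1 Links and Milnor fibres

Let $f\colon(\mathbb C^{n+1},0)\to(\mathbb C,0)$ have an isolated critical point. Denote by $K$ its link, by $\Phi$ its Milnor fibre, and by $\Delta_f(T)$ the characteristic polynomial of the monodromy on $H_n(\Phi)$. We use the following results from [M, §§2, 5, 6, 8]. The last one is due to Levine [L].

**(M1)** Near $0$, the set $f^{-1}(0)$ is a cone on $K$, smoothly so away from the vertex. The manifold $\Phi$ is compact, parallelizable and $(n-1)$-connected, with boundary $K$.

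**(M2)** $K$ is homeomorphic to $S^{2n-1}$ if and only if $\Delta_f(1)=\pm1$.

**(M3)** In that case, and for $n\ne3,7$, the Kervaire invariant of $\Phi$ is $0$ if $\Delta_f(-1)\equiv\pm1$ and $1$ if $\Delta_f(-1)\equiv\pm3\pmod 8$.

Here the Kervaire invariant is the Arf invariant of the quadratic form on $H_n(\Phi;\mathbb Z/2)$ which records whether an embedded $n$-sphere has non-trivial normal bundle [KM, §8]. It is additive under boundary connected sum. The next lemma is a special case of Wall's classification [Wa].

**Lemma 1.1.** *Let $\Phi$ be a compact, parallelizable, $(n-1)$-connected $2n$-manifold bounded by a homotopy sphere, with $b_n(\Phi)=2g$. Suppose that $n\in\{3,7\}$ or that its Kervaire invariant vanishes. Then $\Phi$ is diffeomorphic to the complement of an open disc in $W_g$.*

*Proof.* A stably trivial bundle of rank $n$ on $S^n$ is trivial or isomorphic to $TS^n$, and $TS^n$ is trivial for $n=3,7$. Under either hypothesis, $H_n(\Phi)$ therefore has a symplectic basis represented by embedded spheres with trivial normal bundles. By the Whitney trick, we may assume that dual spheres meet transversally in one point and that there are no other intersections. Neighbourhoods of the $g$ pairs, joined by tubes, form a punctured $W_g$. Its complement in $\Phi$ is a simply connected $h$-cobordism, hence a product. $\square$

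### 1.2 Chain polynomials

We record the eigenvalues of the monodromy of $f$, with multiplicity, as an element $D(f)$ of the group ring $\mathbb Q[\mathbb C^*]$. Let $\Lambda_a$ be the formal sum of the $a$-th roots of unity. Then $\Lambda_1=1$, and $\Lambda_a\Lambda_b=a\Lambda_b$ when $a$ divides $b$.

Suppose that $f$ has an isolated singularity and is weighted homogeneous of degree $1$, with weights $b_j/a_j$ in lowest terms. The formula of Milnor and Orlik [MO] states that
$$D(f)=\prod_j\Big(\frac{\Lambda_{a_j}}{b_j}-1\Big).\tag{1.1}$$
In particular $D$ is multiplicative on sums of such polynomials in disjoint sets of variables. We also have $D(v^a)=\Lambda_a-1$ and $D(uv)=1$.

Fix $e\ge2$, and put
$$f_k(v_1,\dots,v_k)=v_1^e+v_1v_2^e+\dots+v_{k-1}v_k^e,\qquad C_k=\sum_{j=0}^k(-1)^{k-j}\Lambda_{e^j}.$$

**Lemma 1.2.** *The polynomial $f_k$ has an isolated singularity, and $D(f_k)=C_k$. If $k$ is odd, then $1$ is not an eigenvalue. If $k$ is even, then no non-trivial $e$-th root of unity is an eigenvalue.*

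*Proof.* Put $v_0=1$ and $v_{k+1}=0$. At a critical point,
$$e\,v_{j-1}v_j^{e-1}+v_{j+1}^e=0\qquad(1\le j\le k).$$
Multiplying by $v_j$ and descending from $j=k$, we find $v_{j-1}v_j=0$ for all $j$. Hence $v_1=0$, and the displayed equations give $v_{j+1}=0$.

The weight of $v_j$ is $b_j/e^j$, where $b_1=1$ and $b_j=e^{j-1}-b_{j-1}$. Thus $b_j$ is prime to $e$, and
$$b_k=\sum_{j=0}^{k-1}(-1)^{k-1-j}e^j.$$
It follows that $C_{k-1}\Lambda_{e^k}=b_k\Lambda_{e^k}$. Starting from $C_0=1$, formula (1.1) gives inductively $D(f_k)=\Lambda_{e^k}-C_{k-1}=C_k$.

The multiplicity of $1$ in $C_k$ is $\sum_{j=0}^k(-1)^{k-j}$, which vanishes for odd $k$. That of a non-trivial $e$-th root of unity is $\sum_{j=1}^k(-1)^{k-j}$, which vanishes for even $k$. $\square$

## 2. A singular model

Let $d\ge3$, let $m\ge2$ be a divisor of $d$, and put $e=d-1$. Notice that $m$ and $e$ are coprime.

We denote by $X_n(m,d)$ the $m$-fold cyclic cover of $\mathbb{CP}^n$ branched along a smooth hypersurface $\{G=0\}$ of degree $d$. It is the locus $t^m=G$ in the total space of $\mathcal O(d/m)$. The admissible $G$ form a connected family, so by Ehresmann's theorem the diffeomorphism type does not depend on $G$. For the same reason, every smooth hypersurface of degree $d$ in $\mathbb{CP}^{n+1}$ is diffeomorphic to $X_n(d,d)$.

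Take homogeneous coordinates $w,z_0,\dots,z_{n-1}$ on $\mathbb{CP}^n$, and define $X_0$ by
$$t^m=F,\qquad F=z_0w^e+z_0z_1^e+z_1z_2^e+\dots+z_{n-2}z_{n-1}^e.\tag{2.1}$$
Let the circle act on the coordinates with weights
$$\operatorname{wt}(z_j)=(-e)^{n-1-j},\qquad \operatorname{wt}(w)=\operatorname{wt}(z_1),\qquad \operatorname{wt}(t)=0.\tag{2.2}$$
Every monomial in (2.1) has weight zero, so we obtain a non-trivial action on $X_0$. Since $w$ and $z_1$ have equal weights, the line
$$\ell=\{t=z_0=z_2=\dots=z_{n-1}=0\}\subset X_0$$
is fixed pointwise.

**Theorem 2.1.** *The variety $X_0$ has exactly $d$ singular points, and the link of each is homeomorphic to $S^{2n-1}$. In particular $X_0$ is a closed topological manifold.*

*Proof.* The singular points are given by $t=0$ and $dF=0$. With the convention $z_n=0$, the equations $dF=0$ are
$$z_0w^{e-1}=0,\qquad w^e+z_1^e=0,\qquad e\,z_{j-1}z_j^{e-1}+z_{j+1}^e=0\quad(1\le j\le n-1).$$
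As in Lemma 1.2, the last group is equivalent to $z_0z_1=0$ and $z_2=\dots=z_{n-1}=0$. There remain the point $p$ at which only $z_0$ is non-zero, and the $e$ points of $\ell$ at which $w^e+z_1^e=0$.

Near one of the latter points, set $z_1=1$ and use $u=1+w^e$ as a coordinate in place of $w$. Then
$$F=z_0u+f_{n-2}(z_2,\dots,z_{n-1}),\qquad D(F)=C_{n-2}.\tag{2.3}$$
Near $p$, set $z_0=1$. Then
$$F=w^e+f_{n-1}(z_1,\dots,z_{n-1}),\qquad D(F)=(\Lambda_e-1)\,C_{n-1}.\tag{2.4}$$
Since $n-2$ is odd and $n-1$ is even, Lemma 1.2 shows that $1$ is not an eigenvalue in either case. So the order of each eigenvalue $\lambda$ is greater than $1$ and divides a power of $e$.

The eigenvalues for the germ $F-t^m$ are the products $\lambda\zeta$, where $\zeta\ne1$ is an $m$-th root of unity. Because $m$ and $e$ are coprime, the order of $\lambda\zeta$ has at least two distinct prime factors. The cyclotomic polynomial of such an order takes the value $1$ at $T=1$. Therefore $\Delta_{F-t^m}(1)=1$ at every singular point, and the theorem follows from (M1) and (M2). $\square$

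Let $\Delta(T)$ be the product of the characteristic polynomials of the $d$ singular points of $X_0$. The following computation is needed only for $n\ne3,7$.

**Proposition 2.2.** *Modulo $8$,*
$$\pm\Delta(-1)\equiv\begin{cases} m&\text{if $d$ is odd},\\ 1&\text{if $d$ is even and $m$ is odd},\\ e^{(n+1)/2}&\text{if $m$ is even}.\end{cases}$$

*Proof.* By (2.3) and (2.4), the eigenvalues $\lambda$ of all the germs of $F$ together form $E=eC_{n-2}+(\Lambda_e-1)C_{n-1}$. We have $\Lambda_eC_{n-1}=e(C_{n-1}-1)+\Lambda_e$ and $C_{n-1}+C_{n-2}=\Lambda_{e^{n-1}}$, so
$$E=(e-1)\Lambda_{e^{n-1}}+C_{n-2}+\Lambda_e-e.\tag{2.5}$$
Moreover
$$\pm\Delta(-1)=\prod_{\lambda\in E}\ \prod_{\zeta^m=1,\ \zeta\ne1}(1+\lambda\zeta).$$
Raising to a power prime to $e$ permutes the elements of $E$ and preserves their multiplicities.

Suppose that $m$ is odd. The inner product equals $(1+\lambda^m)/(1+\lambda)$ for $\lambda\ne-1$, and these factors multiply to $1$. For $\lambda=-1$ it equals $m$. By (2.5), the multiplicity of $-1$ is $0$ if $e$ is odd, and $(e-1)+1+1=d$ if $e$ is even. Since odd squares are $1$ modulo $8$, this gives the first two cases.

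Suppose that $m$ is even. Then $e$ is odd and $\lambda\ne\pm1$. The inner product is
$$\frac{1-\lambda^m}{1+\lambda}=\frac{(1-\lambda^m)(1-\lambda)}{1-\lambda^2},$$
so $\pm\Delta(-1)=\prod_{\lambda\in E}(1-\lambda)$. Write $E=\sum_ac_a\Lambda_a$. Since $1$ is not an eigenvalue, $\sum_a c_a=0$. Hence the last product is
$$\lim_{T\to1}\prod_a(T^a-1)^{c_a}=\prod_aa^{c_a}=e^{(e-1)(n-1)+(n-1)/2+1}.$$
This is congruent to $e^{(n+1)/2}$ modulo $8$. $\square$

## 3. Circle actions on the smooth varieties

### 3.1 The general case

**Definition 3.1.** The triple $(n,m,d)$ is *exceptional* if $n\ne3,7$ and one of the following holds:

1. $d$ is odd and $m\equiv\pm3\pmod8$;
2. $m$ is even, $n\equiv1\pmod4$, and $d\equiv4$ or $6\pmod 8$.

For $n\ne3,7$, Proposition 2.2 shows that these are exactly the cases in which $\Delta(-1)\equiv\pm3\pmod8$.

**Theorem 3.2.** *Let $n\ge3$ be odd, and suppose that $(n,m,d)$ is not exceptional. Then $X_n(m,d)$ admits an effective continuous circle action.*

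*Proof.* We first show that $X=X_n(m,d)$ is homeomorphic to $X_0\#W_g$, where $2g=\deg\Delta$.

Choose a form $G$ of degree $d$ which defines a smooth hypersurface missing the singular points of $\{F=0\}$. For small $\varepsilon\ne0$, the variety $t^m=F+\varepsilon G$ is smooth, hence diffeomorphic to $X$. Outside small Milnor balls about the singular points, this family is smoothly trivial near $\varepsilon=0$. Inside such a ball it is given by $(F-t^m)/G=-\varepsilon$, where $G$ is a unit, and so it is the Milnor fibre of the singularity. Thus $X$ is obtained from $X_0$ by replacing the cones on the links by the Milnor fibres $\Phi_1,\dots,\Phi_d$ (see also [D, Chapters 3 and 5]).

By Theorem 2.1 these cones are topological balls with bicollared boundaries. Let $\widehat\Phi_i$ be the closed topological manifold obtained by coning off $\partial\Phi_i$. Connected sum of oriented topological manifolds is well defined in these dimensions [K], so
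$$X\cong X_0\#\widehat\Phi_1\#\cdots\#\widehat\Phi_d .$$

The sum of the $\widehat\Phi_i$ is obtained by coning off the boundary of $\Phi_1\natural\cdots\natural\Phi_d$. If $n\ne3,7$, this boundary connected sum has Kervaire invariant zero, by (M3), additivity and Proposition 2.2. So Lemma 1.1 applies in every case, and shows that it is a punctured $W_g$. Hence
$$X\cong X_0\#W_g.\tag{3.1}$$

We now let the circle act on the right-hand side. Choose a point of $\ell$ at which $X_0$ is smooth. The action (2.2) is smooth near this fixed point, and so it is linear in a suitable chart. The tangent representation is $\mathbb R^2\oplus V$, where $\mathbb R^2=T\ell$ is trivial and $V$ is a sum of $n-1$ complex characters.

Since $n$ is odd, we can write $V=V_1\oplus V_2$ with $\dim_{\mathbb C}V_i=(n-1)/2$. The product of unit spheres
$$S(\mathbb R^2\oplus V_1)\times S(\mathbb R^2\oplus V_2)$$
is $S^n\times S^n$ with a smooth circle action. It contains the fixed torus $S(\mathbb R^2)\times S(\mathbb R^2)$, and the tangent representation at each point of this torus is $\mathbb R^2\oplus V$. We may therefore take the equivariant connected sum of $X_0$ with $g$ copies of it, at $g$ points of $\ell$ in the chosen chart.

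This gives a non-trivial continuous circle action on $X_0\#W_g$. We divide by its finite kernel and transport it to $X$ by (3.1). $\square$

### 3.2 The three-dimensional case

No triple with $n=3$ is exceptional, and in this dimension we can say more.

By the Lefschetz theorem for cyclic covers [C], the map $X_n(m,d)\to\mathbb{CP}^n$ induces isomorphisms on homotopy groups in degrees less than $n$. Hence $X=X_3(m,d)$ is simply connected with $H_2(X)=\mathbb Z$, and its cohomology is torsion-free by Poincaré duality. The pullback $x$ of the hyperplane class generates $H^2(X)$, and
$$\int_Xx^3=m,\qquad p_1(X)=\big(4+(d/m)^2-d^2\big)\,x^2 .\tag{3.2}$$
Also $b_3(X)>0$, by (3.1).

**Theorem 3.3.** *Let $X=X_3(m,d)$; for instance, let $X$ be any smooth hypersurface of degree $d\ge3$ in $\mathbb{CP}^4$.*

1. *$X$ admits an effective continuous circle action which is smooth on the complement of $d$ fixed points.*
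2. *$X$ admits no effective continuous action of a two-dimensional torus.*

*Proof.* (1) By Lemma 1.1, each $\Phi_i$ is diffeomorphic to a punctured sum of copies of $S^3\times S^3$. So $X$ is diffeomorphic to $X_1\#W_g$, where the closed smooth manifold $X_1$ is obtained from $X_0$ by replacing the $d$ cones by smooth discs.

By (M1), there is a homeomorphism $X_0\to X_1$ which is a diffeomorphism away from the $d$ vertices. We may form the connected sum at the smooth points used in the proof of Theorem 3.2. Then (3.1) is a diffeomorphism away from the vertices, and the action is smooth there.

(2) Suppose that a two-dimensional torus $T$ acts effectively. By Lemma 3.4 below, $X^T$ has non-zero rational cohomology in odd degree, so it has a component $\Sigma$ of positive dimension. By Lemma 3.5 below, the fixed set of every circle $C\subset T$ has dimension at most $2$. Since all these dimensions are even, both $X^T$ and every $X^C$ have dimension exactly $2$ along $\Sigma$. Borel's formula (A4) then gives $6-2=0$, a contradiction. $\square$

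**Lemma 3.4.** *For every continuous action of a torus $T$ on $X=X_3(m,d)$, the integral spectral sequence of $X\to X_T\to BT$ degenerates. The even rational Betti numbers of $X^T$ sum to $4$, and the odd ones sum to $b_3(X)$.*

*Proof.* The $E_2$ term is torsion-free, so it suffices to work over $\mathbb Q$. The class $x$ survives because $H^1(X)=0$ and $H^3(BT)=0$. Its powers span the even cohomology.

For $\eta\in H^3(X)$, only $d_2\eta$ and $d_4\eta$ can be non-zero. Since $x\eta\in H^5(X)=0$, we have $x\,d_2\eta=0$. As $x^2\ne0$, this gives $d_2\eta=0$. Then $E_4=E_2$, and $x\,d_4\eta=0$ gives $d_4\eta=0$. The statement about Betti numbers follows from (A3). $\square$

**Lemma 3.5.** *An effective continuous action of a circle $C$ on $X=X_3(m,d)$ has no four-dimensional fixed component.*

*Proof.* Suppose that $Y$ is such a component. Write $H^*(BC)=\mathbb Z[u]$, and let $\hat x\in H^2_C(X)$ lift $x$.

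We first determine the fixed set. On a component $Z$ of $X^C$, the class $\hat x$ restricts to $x|_Z+a_Zu$ for some integer $a_Z$. Let $r_Z$ be the least integer with $(x|_Z)^{r_Z}=0$ rationally. Clearly $r_Z\le b_{\rm ev}(Z)$, the sum of the even Betti numbers of $Z$.

The product $\prod_Z(\hat x-a_Zu)^{r_Z}$ vanishes rationally on $X^C$. By Lemma 3.4 and (A3), it vanishes in $H^*_C(X;\mathbb Q)$. Since $x^3\ne0$, we get
$$4\le\sum_Zr_Z\le\sum_Zb_{\rm ev}(Z)=4.$$
So $r_Z=b_{\rm ev}(Z)$ for each $Z$. In particular $r_Y\ge2$, whence $b_2(Y)\ge1$ and $b_{\rm ev}(Y)\ge3$. As $r_Y\le3$, we conclude that $b_2(Y)=1$ and $X^C=Y\sqcup\{q\}$ for a single point $q$.

Next we show that the action is free off $X^C$. Let $p$ be a prime. By (A1), $Y$ is a component of $X^{\mathbb Z/p}$. Its total Betti number modulo $p$ is at least its total rational Betti number, which is one less than that of $X$. By (A2), the rest of $X^{\mathbb Z/p}$ has total Betti number at most one, so it equals $\{q\}$. Hence $X^{\mathbb Z/p}=X^C$ for all $p$.

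The integral form of (A3) now gives a ring isomorphism
$$R:=H^{\rm ev}_C(X;\mathbb Z)/(u-1)\ \cong\ H^{\rm ev}(Y;\mathbb Z)\times\mathbb Z.\tag{3.3}$$
By Lemma 3.4, $R$ is free of rank $4$. A basis is given by lifts of generators of $H^0(X)$, $H^2(X)$, $H^4(X)$ and $H^6(X)$.

Integration over the fibre defines $\int\colon R\to\mathbb Z$. The pairing $\int\alpha\beta$ is unimodular. Indeed, its matrix in this basis vanishes above the antidiagonal, and on the antidiagonal it is the Poincaré pairing of $X$. So the pairing is unimodular on each factor of (3.3). If $h$ generates $H^2(Y;\mathbb Z)\cong\mathbb Z$, the same triangular shape on the first factor gives
$$\int(h^2,0)=\pm1,\qquad\int(0,1)=\pm1 .$$

After subtracting a multiple of $u$, we may assume that $\hat x=(kh,a)$ for integers $k$ and $a$. We have $\int\hat x^3=m$ and $\int\hat x^2=0$. Therefore
$$m=\int\hat x^3=\pm a^3,\qquad m=\int\hat x^2(\hat x-a)=\pm ak^2 .$$
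Thus $|k|=|a|$, and $\hat x$ is divisible by $a$ in $R$. But $\hat x$ belongs to a basis of $R$. So $|a|=1$ and $m=1$, contrary to $m\ge2$. $\square$

## 4. An application: Calabi–Yau and canonically polarized manifolds

The canonical bundle of $X_n(m,d)$ is the pullback of $\mathcal O(d-d/m-n-1)$. For $n=3$ it is trivial when $(m,d)$ is $(5,5)$, $(3,6)$ or $(2,8)$.

We recall the obstruction of Dessai and Wiemeler [DW, Theorem 3.3]. Let $M$ be a closed oriented smooth $6$-manifold with torsion-free homology, $b_1(M)=0$ and $H^2(M)=\mathbb Zx$. Suppose that $x^3\ne0$, that $\chi(M)<4$, and that $p_1(M)=\rho x^2$ with $\rho\le0$. Then $M$ has no non-trivial smooth circle action. By (3.2) and $b_3>0$, this applies to every $X_3(m,d)$. Together with Theorem 3.3 it gives the following.

**Corollary 4.1.** *Let $X$ be the quintic threefold, the sextic triple solid, the octic double solid, or a smooth hypersurface of general type in $\mathbb{CP}^4$. The largest dimension of a torus acting effectively on $X$ is one for continuous actions, and zero for smooth actions.*

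**Example 4.2.** For the quintic, the singular model is
$$t^5=z_0(w^4+z_1^4)+z_1z_2^4,$$
and the weights on $(t,z_0,z_1,w,z_2)$ are $(0,16,-4,-4,1)$. There are four singular points of Milnor number $12$ and one of Milnor number $156$. Their sum is $204$, the third Betti number of the smooth quintic. The resulting action fixes a surface of genus $102$ and two isolated points. This fixed set has Euler characteristic $-200$, as does the quintic.

In higher dimensions Theorem 3.2 has the following consequence.

**Corollary 4.3.** *Let $n\ge3$ be odd.*

1. *Every smooth hypersurface in $\mathbb{CP}^{n+1}$ of degree $d\equiv0,\pm1,2\pmod8$ admits an effective continuous circle action. The same holds for every even $d$ when $n\equiv3\pmod4$, and for every $d$ when $n=3$ or $7$. Infinitely many of these hypersurfaces have ample canonical bundle.*
2. *If $n\not\equiv1\pmod8$, there is a simply connected Calabi–Yau $n$-fold with $b_2=1$ which admits an effective continuous circle action.*

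*Proof.* For (1), the degrees $1$ and $2$ give homogeneous spaces. In the other cases $(n,d,d)$ is not exceptional. For (2), take $X_n(2,2n+2)$ if $n\equiv3\pmod4$, and $X_n(n+2,n+2)$ if $n\equiv5\pmod8$. $\square$

## A. Appendix: continuous torus actions

Let a torus $T$ act continuously and effectively on a closed, connected, oriented topological $N$-manifold $M$. Such an action has finitely many orbit types. We use Čech cohomology, and refer to [Bo], [Br] and [H] for the following facts.

**(A1)** The components of the fixed set of a non-trivial subtorus are compact orientable cohomology manifolds over $\mathbb Z$. Those of a subgroup $\mathbb Z/p\subset T$ are compact orientable cohomology manifolds over $\mathbb F_p$. In both cases the codimension is even and positive. A connected cohomology manifold contains no proper closed cohomology submanifold of the same dimension.

**(A2)** (Smith inequality.) $\dim H^*(M^{\mathbb Z/p};\mathbb F_p)\le\dim H^*(M;\mathbb F_p)$.

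**(A3)** (Localization.) The restriction $H^*_T(M;\mathbb Q)\to H^*_T(M^T;\mathbb Q)$ becomes an isomorphism after inverting the non-zero homogeneous elements of $H^*(BT;\mathbb Q)$. If $H^*_T(M;\mathbb Q)$ is free over this ring, the restriction is injective, and $M$ and $M^T$ have the same sums of even and of odd Betti numbers. If $T$ is a circle acting freely off $M^T$, the restriction with integer coefficients becomes an isomorphism after inverting a generator of $H^2(BT;\mathbb Z)$.

**(A4)** (Borel's formula.) Let $y\in M^T$, and let $r(H)$ be the dimension of $M^H$ at $y$. Then
$$N-r(T)=\sum_H\big(r(H)-r(T)\big),$$
where $H$ runs over the subtori of codimension one.
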